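\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{palatino}

\newtheorem*{maintheo}{Main Theorem}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem{lemma}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\LK}{\mathrm{LK}}
\newcommand{\Bur}{\mathrm{Bur}}
\newcommand{\Mon}{\mathrm{Mon}}
\newcommand{\s}{\sigma}
\newcommand{\la}{\lambda}

\title{\textbf{Minimality of the Lawrence--Krammer\\ representation\\
of the braid group of type $\mathbf{A_{n-1}}$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

\subsection*{The Problem and the Main Results}

In this paper we find the least dimension of a faithful linear representation of the braid group $B_n$, for every $n\geq 30$. The Lawrence--Krammer representation $\LK_n(q,t)$ has dimension $n(n-1)/2$, and Bigelow \cite{Big2} and Krammer \cite{Kr2} proved that it is faithful for generic values of its two parameters. Levaillant \cite{Lev} found the values at which it becomes reducible. There it breaks into smaller pieces, one of which can have dimension $n(n-1)/2-1$. We ask whether one of these pieces, or any other smaller representation, can still be faithful. The answer is no.

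\begin{maintheo}
Let $n\geq 30$. Over any field, a faithful representation of $B_n$ has dimension at least $n(n-1)/2$. If equality holds, then over the algebraic closure the representation is an irreducible Lawrence--Krammer representation $\LK_n(q,t)$, twisted by a character.

In particular, the least dimension of a faithful real or complex representation of $B_n$ is exactly $n(n-1)/2$.
\end{maintheo}

The Main Theorem follows from a statement which reaches almost twice as far. Put
\[
d(n)=\min\bigl\{(n-4)(n-5),\ 3^{\lfloor n/5\rfloor}\bigr\}.
\]
Then $d(n)>n(n-1)/2$ for $n\geq 30$, and $d(n)=(n-4)(n-5)$ for $n\geq 35$. In the next two theorems the field is algebraically closed, of any characteristic.

\begin{theoA}
Let $n\geq 30$. Let $V$ be a representation of $B_n$ of dimension less than $d(n)$ whose kernel is central. Then some composition factor of $V$ is an irreducible representation $\LK_n(q,t)$, twisted by a character.
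\end{theoA}

Thus for $n\geq 35$ no faithful irreducible representation has dimension strictly between $n(n-1)/2$ and $(n-4)(n-5)$. The exact constant in the Main Theorem comes from the following link between reducibility and faithfulness.

\begin{theoB}
Let $n\geq 11$, and let $q,t$ be any nonzero scalars. If $\LK_n(q,t)$ is reducible, then its kernel is not central. In particular, neither $\LK_n(q,t)$ nor any of its composition factors is faithful.
\end{theoB}

Some lower bound on $n$ is needed in the Main Theorem, since the Burau representation of $B_4$, of dimension $3$, is faithful \cite{BBB}. We do not claim that $30$ is the best bound. We also do not decide which of the irreducible representations $\LK_n(q,t)$ are faithful.

\subsection*{The Approach}

Say that a representation has degree at most $k$ if the product of the operators $\s_a-1$, taken over any $k+1$ disjoint arcs $a$, is zero. The Burau representation has degree $1$ and the Lawrence--Krammer representation has degree $2$. By restricting to many commuting copies of $B_5$, we show in Section 3 that a small irreducible representation has degree at most $3$ after a twist.

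In Section 4 we study the image of a product of $k$ such operators. A surgery on arcs shows that this small subspace bounds the dimension from below and, for $k\leq 2$, determines the representation. Sections 5 and 6 then show that the only candidates for a small faithful representation are composition factors of some $\LK_n(q,t)$.

In Section 7 we produce a kernel at each reducible specialization. In the two main cases we hook an arc around a puncture or around the boundary of the disc. This gives a free group of braids whose image is metabelian.

\subsection*{Some History and Recent Developments}

The Burau representation is unfaithful for $n\geq 5$, by work of Moody \cite{Moo}, Long and Paton \cite{LP} and Bigelow \cite{Big1}. The representation introduced by Lawrence \cite{Law} and Krammer \cite{Kr1} was the first to be proved faithful for all $n$. Zinno \cite{Zin} identified it with a representation of the BMW algebra; the parameters $l,r$ of \cite{Lev} correspond to $q=r^{-2}$ and $t=r^3/l$. When the Hecke algebra is semisimple, the reducible specializations are determined in \cite{Lev,LW}. They are $t=-1$, $qt=1$, $q^nt^2=1$ and $q^nt=1$. Hoang and Souli\'e \cite{HS} recently computed the invariants and coinvariants of all complex specializations. We reprove the part of these results that we need, because we must allow all parameters and all fields.

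In the other direction, Formanek \cite{For} and Sysoeva \cite{Sy1,Sy2} classified the irreducible complex representations of dimension at most $n+1$ for $n\geq 10$. None of them is faithful. This gives the lower bound $n+2$, which is the best that we know of in the literature. Larsen and Rowell \cite{LR} reached dimension $2n-9$ for unitary representations. For mapping class groups, Brevidelli \cite{Bre} has recently obtained a lower bound that is quadratic in the genus.

Several ideas below come from earlier work. The study of $\s_i-1$ goes back to \cite{For,Sy1}. Our degree is modelled on that of polynomial coefficient systems \cite{RW}, and its use on James's theorem for symmetric groups \cite{Jam}. The surgery is in the spirit of Hatcher \cite{Hat}. The reduction of faithfulness to composition factors is due to Long \cite{Lon}. The search for a kernel on two subsurfaces which intersect, but whose interaction the representation fails to detect, follows \cite{Moo,LP,Big1}.

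\section{Background and Notations}

From now on $K$ is an algebraically closed field, and modules are finite-dimensional over $K$. To \emph{twist} a module by $\la\in K^\times$ is to multiply the action of each generator $\s_i$ by $\la$.

We view $B_n$ as the mapping class group of a disc $D$ with punctures $1,\dots,n$ on a horizontal line; see \cite{FM}. An \emph{arc} is an embedded path that joins two distinct punctures and meets no other puncture. We write $\s_a$ for the half twist along an arc $a$, so that $g\s_ag^{-1}=\s_{g(a)}$, and we put
\[
x_a=\s_a-1 .
\]
The segment from $i$ to $i+1$ is $e_i$, and $\s_i=\s_{e_i}$, $x_i=x_{e_i}$. The full twist on the first $m$ strands is $\Delta_m^2$. The braid group of a subdisc $Y$ is $B(Y)$.

A \emph{$k$-system} is a family of $k$ pairwise disjoint arcs. Disjoint arcs have no common endpoint. The group $B_n$ acts transitively on $k$-systems, and more generally on families of disjoint embedded paths of arcs of prescribed lengths.

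A \emph{triangle} is a closed disc bounded by three arcs, whose only punctures are its three vertices. If its sides are $b,\beta',\beta''$, then after possibly exchanging $\beta'$ and $\beta''$ we have
\begin{equation}\label{tri}
\s_{\beta'}(\beta'')=b .
\end{equation}

\begin{definition}
A module has \emph{degree at most $k$} if $x_{a_1}\cdots x_{a_{k+1}}$ acts as zero for every $(k+1)$-system $a$. Its \emph{degree} is the least such $k$. A module is \emph{deficient} if its kernel is not contained in the centre of $B_n$.
\end{definition}

We use the following known facts, for $n\geq 5$.
\begin{itemize}
\item[(F1)] A non-central normal subgroup of $B_n$ contains a pseudo-Anosov braid, and its centralizer is the centre of $B_n$ (\cite[Chapter 7]{Iva}, \cite{Lon}).
\item[(F2)] Two pure braids that do not commute generate a free group of rank two \cite{LM}.
\item[(F3)] The commutator subgroup of $B_5$ is perfect \cite{GL}.
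\item[(F4)] The Burau representation over $\mathbb Z[q^{\pm1}]$ has a non-central kernel \cite{Big1}.
\end{itemize}

\begin{lemma}\label{def}
Let $n\geq 5$.
\begin{itemize}
\item[(a)] A twist of a deficient module is deficient.
\item[(b)] A module is deficient if and only if all its composition factors are.
\item[(c)] A module is deficient if its restriction to some $B_m$ with $m<n$ is unfaithful.
\end{itemize}
\end{lemma}

\begin{proof}
Let $N_1,N_2$ be non-central normal subgroups. By (F1), $[N_1,N_2]\neq 1$. As the centre meets the commutator subgroup trivially, $[N_1,N_2]$ is non-central. Taking $N_1=N_2$ to be the kernel gives (a).

If all composition factors are deficient, the same remark shows that the intersection $N$ of their kernels is non-central. The group $N$ acts unipotently, so some term of its derived series acts trivially, and that term is again non-central. The converse in (b) is clear. For (c), note that $B_m$ meets the centre of $B_n$ trivially.
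\end{proof}

Three families of modules will appear.

\medskip\noindent\textbf{The Burau module} $\Bur_n(q)$ has basis $f_1,\dots,f_n$, with
\[
\s_if_i=f_{i+1},\qquad \s_if_{i+1}=qf_i+(1-q)f_{i+1},
\]
the other basis vectors being fixed. It has degree $1$ and is deficient by (F4). The differences $f_{i+1}-f_i$ span the reduced Burau module, on which $\Delta_n^2$ acts by $q^n$.

\medskip\noindent\textbf{The monomial module} $\Mon_n^k(\mu,\nu)$, for $k=1,2$ and $\mu,\nu\in K^\times$, has a basis $f_J$ indexed by the $k$-element subsets $J$ of $\{1,\dots,n\}$. The generator $\s_i$ sends $f_J$ to $\varepsilon f_{(i,i+1)J}$, where $\varepsilon$ is $1$, $\mu$ or $\nu$ according as $J$ contains $0$, $1$ or $2$ of the punctures $i,i+1$. This module has degree at most $k$. It is deficient because pure braids act diagonally.

\medskip\noindent\textbf{The Lawrence--Krammer module} $\LK_n(q,t)$, for $q,t\in K^\times$, has basis $v_{jk}$, $1\leq j<k\leq n$. With Krammer's sign convention for $t$, the action is
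\begin{equation}\label{lk}
\begin{aligned}
\s_iv_{i,i+1}&=tq^2\,v_{i,i+1},\\
\s_iv_{ik}&=v_{i+1,k}, && k>i+1,\\
\s_iv_{i+1,k}&=q\,v_{ik}+(1-q)v_{i+1,k}+(q^2-q)\,v_{i,i+1}, && k>i+1,\\
\s_iv_{ji}&=v_{j,i+1}, && j<i,\\
\s_iv_{j,i+1}&=q\,v_{ji}+(1-q)v_{j,i+1}+(q^2-q)t\,v_{i,i+1}, && j<i,
\end{aligned}
\end{equation}
and $\s_iv_{jk}=v_{jk}$ when $\{j,k\}$ misses $\{i,i+1\}$. The last rule shows that the degree is at most $2$. For $m\leq n$ the $v_{jk}$ with $k\leq m$ span a $B_m$-submodule, which is $\LK_m(q,t)$. From \eqref{lk}, the braid $\gamma=\s_{n-1}\cdots\s_1$ acts by
\begin{equation}\label{rot}
\gamma v_{jk}=q^2v_{j-1,k-1}\quad(j>1),\qquad \gamma v_{1k}=tq^2v_{k-1,n}.
\end{equation}
Hence $\Delta_n^2=\gamma^n$ acts by the scalar $q^{2n}t^2$.

\section{Representations of Small Dimension}

\subsection{Splitting arcs}

Suppose that an arc $b_j$ of a system $b$ is a side of a triangle disjoint from the other arcs of $b$. Replacing $b_j$ by either of the other two sides gives systems $b'$ and $b''$. We say that $b$ \emph{splits} into $b'$ and $b''$ along $b_j$.

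Two systems are always drawn so that their common points are transverse crossings or common endpoints. We say that $b$ is \emph{reduced} with respect to $a$ if it can be drawn so that each of its arcs has at most one point on $a$. In that case $a\cup b$ is a forest. Its complement is connected, so the unused punctures can be joined in pairs by disjoint arcs that avoid it.

\begin{lemma}\label{split}
Let $a$ be a $k$-system and $b$ an $h$-system, with $n>2k+2h$. Suppose that some arc of $b$ has at least two points on $a$. Then $b$ splits along such an arc into two systems, each having fewer points on $a$ than $b$ has.

Consequently, if subspaces $F_b$ satisfy $F_b\subseteq F_{b'}+F_{b''}$ for every splitting, then the sum of all the $F_b$ equals the sum of those with $b$ reduced.
\end{lemma}

\begin{proof}
Call a subarc of $b$ between two consecutive points of $a\cap b$ a \emph{bridge}. Removing the interiors of the bridges from $a\cup b$ leaves a forest, whose complement is connected. Some puncture $p$ lies on neither $a$ nor $b$. In the complement of the forest, and avoiding the other punctures, draw an embedded path from $p$ to a bridge. Stop it at the first bridge it meets, say on $b_j$.

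Pulling $b_j$ along this path to $p$ gives two arcs which bound a thin triangle with $b_j$. They share between them the points of $b_j\cap a$, and each receives at least one. This is the required splitting. The last statement follows by induction.
\end{proof}

\subsection{A bound on the degree}

\begin{lemma}\label{local}
Let $n\geq 30$ and $\dim V<d(n)$. For any eight disjoint arcs $a_i,c_i$ $(1\leq i\leq4)$, the product $\prod_{i=1}^4(\s_{a_i}-\s_{c_i})$ acts as zero on $V$.
\end{lemma}

\begin{proof}
The group $B_5$ has no simple module of dimension $2$. Indeed, if $\s_1$ were scalar on such a module, all generators would be. Otherwise the centralizer of $\s_1$ is commutative, so $\s_3$ and $\s_4$ commute. The braid relations then make all generators equal.

Let $m=\lfloor n/5\rfloor$, and let $G_1,\dots,G_m$ be the braid groups of $m$ consecutive blocks of five punctures. A composition factor of $V$ under $G=G_1\times\dots\times G_m$ is a tensor product of simple $G_i$-modules. Suppose that exactly $j$ of these have dimension greater than one. Conjugating by braids that permute the blocks gives $\binom mj$ non-isomorphic composition factors, so
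\[
\dim V\geq \binom mj 3^j .
\]
The right side is log-concave in $j$. For $4\leq j\leq m$ it is therefore at least $\min\{81\binom m4,3^m\}$. This minimum is $3^6$ when $m=6$, and it exceeds $25m^2>(n-4)(n-5)$ when $m\geq7$. Hence $j\leq3$.

Let $I_i$ be the ideal of $K[G_i]$ generated by the elements $g-1$ with $g\in[G_i,G_i]$. The augmentation ideal of a perfect group equals its square, so $I_i^2=I_i$ by (F3). Thus the $G$-module $M=I_1I_2I_3I_4V$ satisfies $I_iM=M$ for $i\leq 4$. A simple quotient of $M$ would have $j\geq4$, so $M=0$. Finally, up to conjugation we may take $a_i$ and $c_i$ in the $i$-th block, and then $\s_{a_i}-\s_{c_i}\in I_i$.
\end{proof}

\begin{Prop}\label{deg}
Let $n\geq30$, and let $V$ be a simple module with $\dim V<d(n)$. Then some twist of $V$ has degree at most $3$.
\end{Prop}

\begin{proof}
For an ordered $2k$-system $b=(b_1,b_1^*,\dots,b_k,b_k^*)$, put
\[
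E_b=\prod_{i=1}^k(\s_{b_i}-\s_{b_i^*})\,V .
\]
Let $k\geq 0$ be the largest integer for which these spaces are nonzero. By Lemma \ref{local}, $k\leq 3$.

\emph{Step 1: all half twists along arcs disjoint from $b$ act in the same way on $E_b$.} Let $c,c'$ be two such arcs. If they are disjoint, the claim follows from the maximality of $k$. If they have one common point, compare both with a third arc disjoint from $b\cup c\cup c'$. Otherwise apply Lemma \ref{split} to the systems $(c)$ and $(b,c')$. It splits $c'$ into arcs $\beta',\beta''$, disjoint from $b$, with fewer points on $c$. By \eqref{tri}, $\s_{c'}=\s_{\beta'}\s_{\beta''}\s_{\beta'}^{-1}$, and we conclude by induction.

Choose an eigenvalue $\la$ of this common operator, and let $F_b\subseteq E_b$ be its eigenspace. Then $gF_b=F_{g(b)}$ for every braid $g$. Since $V$ is simple, it is the sum of the $F_b$.

\emph{Step 2: $F_b\subseteq F_{b'}+F_{b''}$ for every splitting.} By symmetry suppose that the split arc is $b_1$. Name the new sides as in \eqref{tri}, with $\beta'$ in $b'$ and $\beta''$ in $b''$. The braid $g=\s_{\beta'}\s_{b_1^*}^{-1}$ carries $b''$ to $b$. So each $v\in F_b$ equals $gw$ for some $w\in F_{b''}$, and
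\[
v-w=(\s_{\beta'}-\s_{b_1^*})\,\s_{b_1^*}^{-1}w\in E_{b'} .
\]
A half twist along an arc disjoint from $b$ and from the triangle acts by $\la$ on both $v$ and $w$. Hence $v-w\in F_{b'}$.

\emph{Step 3.} Let $a$ be a $(k+1)$-system. By Lemma \ref{split}, $V$ is the sum of the $F_b$ with $b$ reduced with respect to $a$. For such a $b$ there is a $(k+1)$-system $c$ disjoint from $a\cup b$, because $n\geq 8k+4$. For $v\in F_b$ we get
\[
\prod_{i=1}^{k+1}(\s_{a_i}-\la)\,v=\prod_{i=1}^{k+1}(\s_{a_i}-\s_{c_i})\,v=0 .
\]
So the twist of $V$ by $\la^{-1}$ has degree at most $k$.
\end{proof}

\section{The Top Layer}

In this section $k\geq1$, $n>4k$, and $M$ is a module of degree at most $k$. For $1\leq i\leq k$ put
\[
a_i=e_{3i-2},\qquad c_i=e_{3i-1},\qquad \delta_i=\s_{a_i}\s_{c_i},
\]
so that $\delta_i(a_i)=c_i$. Write $P=x_{a_1}\cdots x_{a_k}$ and $P'=x_{c_1}\cdots x_{c_k}$. Let $H$ be the stabilizer of the unordered system $a$.

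\begin{definition}
The \emph{top layer} of $M$ is $E=PM$. A subspace $F\subseteq E$ is \emph{stable} if $HF=F$ and $x_{c_i}F\subseteq\delta_iF$ for all $i$.
\end{definition}

The space $E$ is itself stable. Half twists along arcs disjoint from $a$ act trivially on it.

\subsection{Stable subspaces}

\begin{Prop}\label{stable}
Let $F$ be stable, and let $W$ be the submodule that it generates. Then $PW\subseteq F$. If $P'F=0$, then $PW=0$.
\end{Prop}

\begin{proof}
For an unordered $k$-system $b=g(a)$, put $F_b=gF$. This is well defined, and $W=\sum_bF_b$. By a change of coordinates, the hypotheses give two rules for an arc $c$.
\begin{itemize}
\item[(i)] If $c$ is disjoint from $b$, then $x_cF_b=0$.
\item[(ii)] If $c$ meets $b$ only in one endpoint of $b_j$, then $x_cF_b\subseteq F_{b'}$, where $b'$ is $b$ with $b_j$ replaced by $c$.
\end{itemize}
For a splitting, \eqref{tri} and (ii) give
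\[
F_b=\s_{\beta'}F_{b''}\subseteq F_{b''}+x_{\beta'}F_{b''}\subseteq F_{b''}+F_{b'} .
\]
By Lemma \ref{split}, it is enough to compute $PF_b$ for $b$ reduced with respect to $a$.

If some $a_i$ misses $b$, then $PF_b=0$ by (i). Otherwise each $a_i$ has exactly one point on $b$, and these points lie on distinct arcs of $b$. If such a point is a crossing, split the arc of $b$ by pulling it along $a_i$ to an endpoint of $a_i$. We may thus assume that all $k$ points are common endpoints. Applying (ii) $k$ times gives $PF_b\subseteq F_a=F$. Moreover some braid $g$ now carries the pair $(a,c)$ to the pair $(b,a)$, so $PF_b=gP'F$.
\end{proof}

\begin{Cor}\label{dim}
Let $V$ be simple of degree $k$, with top layer $E$. The only stable subspaces of $E$ are $0$ and $E$. The number $\rho=\dim P'E$ is positive, and
\[
\dim V\geq\rho\binom{n-2k}{k}.
\]
\end{Cor}

\begin{proof}
A nonzero stable subspace $F$ generates $V$, so $E=PV\subseteq F$. Since $PV\neq0$, Proposition \ref{stable} also gives $\rho\geq1$.

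There are $\binom{n-2k}k$ sequences $I=(i_1,\dots,i_k)$ in $\{1,\dots,n-2\}$ with $i_{h+1}\geq i_h+3$ for all $h$. For each of them put
\[
E_I=x_{i_1}\cdots x_{i_k}V,\qquad P'_I=x_{i_1+1}\cdots x_{i_k+1}.
\]
Then $\dim P'_IE_I=\rho$. Suppose that $P'_IE_J\neq0$. Since the degree is $k$, every arc $e_{i_h+1}$ meets some arc of the system $J$. No arc of $J$ meets two of them. It follows that $e_{i_h+1}$ meets $e_{j_h}$, so $j_h\geq i_h$ for all $h$.

The map $\bigoplus_JE_J\to\bigoplus_IV$ with components $P'_I$ is therefore block triangular, with diagonal blocks of rank $\rho$. It factors through $V$, which gives the bound.
\end{proof}

\subsection{Operators on the top layer}

Define operators on $E$ by
\[
s_i=\s_{a_i},\qquad \eta_i=\s_{a_i}+x_{a_i}x_{c_i},\qquad Q_i=\s_{c_i}\s_{a_i}^2\s_{c_i}.
\]
Operators with different indices commute.

\begin{lemma}\label{rel}
Fix $i$, drop it from the notation, and put $\alpha=1-s^{-1}\eta$. On $E$ we have
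\begin{gather}
\eta^2=\eta,\qquad \eta s\eta=s^2\eta,\qquad s^2\eta=\eta s^2,\label{R}\\
x_c=\delta\alpha,\qquad Q=s(\eta+s^{-1}\eta s-1).\label{Q}
\end{gather}
\end{lemma}

\begin{proof}
Extend $a_i,c_i$ to an embedded path of four arcs $d_0,\,d_1=a_i,\,d_2=c_i,\,d_3$ disjoint from the other $a_j$. In this proof $\s_p$ and $x_p$ refer to $d_p$. They act on $U=\prod_{j\neq i}x_{a_j}M$, and $E=x_1U$. On $U$ we have $x_px_{p'}=0$ for $|p-p'|\geq2$.

For $p=1,2,3$, the braid relation gives two expressions for one operator:
\[
y_p=x_{p-1}x_px_{p-1}+x_{p-1}^2+x_{p-1}=x_px_{p-1}x_p+x_p^2+x_p .
\]
They show that $y_p$ is killed on both sides by $x_{p+1}$ and by $x_{p-2}$, whenever these are defined.

For $p=1,2$, the braid $\s_{p-1}\s_p\s_{p+1}$ conjugates $y_p$ to $y_{p+1}$, and $\s_{p+1}\s_p\s_{p-1}$ conjugates $y_{p+1}$ to $y_p$. Cancelling the factors that act trivially, we get
\[
\s_py_p=y_{p+1}\s_p,\qquad \s_py_{p+1}=y_p\s_p\qquad\text{on }U .
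\]
Put $Y_p=y_pU$. Then $\s_1$ exchanges $Y_1$ and $Y_2$, and $\s_2Y_2=Y_3$. Also $x_2Y_1=0$ and $x_1Y_3=0$.

We have $\eta(x_1w)=y_2w$ for $w\in U$. So $\eta$ has image $Y_2$ and commutes with $s^2$, and $\eta'=s^{-1}\eta s$ has image $Y_1$. For $z\in Y_2$ we have $x_1\s_2z=0$, hence $\eta z=\s_1z-x_1z=z$. For $z\in Y_1$ we have $\eta z=\delta z=sz$. This proves \eqref{R}.

Let $v\in E$. Expanding $\delta=\s_1\s_2$ gives $\delta v=x_2v+\eta v$. Since $s^{-1}\eta v\in Y_1$, we have $\eta v=\delta s^{-1}\eta v$. Hence $x_2v=\delta\alpha v$.

Next, $x_1\delta v=(\eta-s)v+(s-1)\eta v=\beta v$, where $\beta=s(\eta-1)$. Using $\s_2\delta=\delta\s_1$, we find
\[
Qv=\s_2\s_1\delta v=\s_2(\delta v+\beta v)=\beta v+\delta(s+\alpha\beta)v .
\]
By \eqref{R}, $s+\alpha\beta=\eta'$. Its image is $Y_1$, where $\delta$ acts as $s$. So $Q=\beta+s\eta'$.
\end{proof}

From now on $k\leq2$. For $k=2$, let $\theta\in H$ be the positive permutation braid that exchanges the blocks $\{1,2,3\}$ and $\{4,5,6\}$, preserving the order in each. Conjugation by $\theta$ exchanges $s_1$ with $s_2$ and $\eta_1$ with $\eta_2$. We regard a top layer as a module over the operators $s_i$, $\eta_i$ and, if $k=2$, $\theta$.

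\begin{Prop}\label{compare}
Let $k\leq 2$, and let $V$ be simple of degree $k$. Then its top layer $E$ is a simple module. If $M$ has degree at most $k$ and its top layer contains a copy of $E$, then $V$ is a composition factor of $M$.
\end{Prop}

\begin{proof}
We first list generators of $H$. Collapsing each $a_i$ to a marked point maps $H$ onto a mixed braid group, with kernel generated by the $\s_{a_i}$. Forgetting the $n-2k$ remaining punctures maps that group onto $B_k$. For $k=2$ the image of $\theta$ generates $B_2$.

The kernel of the second map is the braid group of the remaining punctures in the disc minus the $k$ marked points. It is generated by half twists together with one loop around each marked point. These loops can be taken along any disjoint arcs that start at distinct punctures, and along the $c_i$ they are the $Q_i$. So $H$ is generated by the $\s_{a_i}$, the $Q_i$, the braid $\theta$ if $k=2$, and half twists along arcs disjoint from $a$.

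By \eqref{Q}, every submodule of a top layer is therefore stable. Corollary \ref{dim} now shows that $E$ is simple.

Let $F\subseteq E\oplus PM$ be the graph of an embedding of $E$ in $PM$. It is a stable subspace of the top layer of $V\oplus M$. The submodule $W$ that it generates satisfies $PW\subseteq F$. If $W$ contained $V$, then $F$ would contain $E\oplus0$, which is false. So $W\cap V=0$ and $W$ embeds in $M$. The projection of $W$ to $V$ is nonzero, hence onto.
\end{proof}

\section{The Case $k=1$}

We list the simple modules for two operators $s,\eta$ which satisfy \eqref{R}, with $s$ invertible. On such a module $s^2$ is a scalar $u$. If $\eta\neq0$, choose $z\neq0$ with $\eta z=z$. Then $\eta(sz)=uz$, so $z$ and $sz$ span the module. There are three possibilities.
\begin{itemize}
\item The module $S(q)$ has dimension one, with $s=-q$ and $\eta=0$. Here $\alpha=1$.
\item The module $T(u)$ has basis $z,sz$. Here $\alpha$ has rank one. Also $u\neq1$, since otherwise $z-sz$ would span a submodule.
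\item The module has dimension one and $\eta=1$. Then $\eta s\eta=s^2\eta$ forces $s=1$, so $\alpha=0$.
\end{itemize}

\begin{Prop}\label{one}
Let $n\geq5$. A simple module of degree $1$ has top layer $S(q)$ or $T(u)$. In the first case it is a composition factor of $\Bur_n(q)$, and in the second case of a monomial module. Every module of degree at most $1$ is deficient.
\end{Prop}

\begin{proof}
The third possibility is excluded, because $\rho$ is the rank of $\alpha$ by \eqref{Q}, and $\rho\geq1$.

The top layer of $\Bur_n(q)$ is spanned by $f_2-f_1$, and on it $s=-q$ and $\eta=0$. For $\mu^2=u\neq1$, the top layer of $\Mon_n^1(\mu,1)$ is spanned by $f_{\{1\}}$ and $f_{\{2\}}$. It is $T(u)$, with $z=f_{\{2\}}$. Now apply Proposition \ref{compare}. The last statement follows from Lemma \ref{def}(b).
\end{proof}

\section{The Case $k=2$}

Here $n\geq 9$ and $P=x_1x_4$. We first compute the top layer of $\LK_n(q,t)$. Put $u_k=v_{2k}-v_{1k}$ for $k\geq3$. With $s=\s_1$ and $\eta=\s_1+x_1x_2$, the formulas \eqref{lk} give
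\begin{equation}\label{uk}
su_k=-qu_k+(q^2-q)v_{12}\quad(k\geq3),\qquad \eta u_k=0\quad(k\geq4).
\end{equation}
The operator $P$ kills every $v_{jk}$ except $v_{14},v_{24},v_{15},v_{25}$. It sends these to $w$, $-qw$, $-qw$ and $q^2w$, where $w=u_5-u_4$. So the top layer is the line $Kw$. By \eqref{uk} and conjugation by $\theta$, it is $S(q)\otimes S(q)$.

The full twist on either block of three strands is $s_i^2Q_i$, and acts on $w$ by $q^3$. The braid $\Delta_6^2$ is the product of $\theta^2$ and these two full twists, and acts on $w$ by $q^{12}t^2$. Hence $\theta^2w=q^6t^2w$. The eigenvalue of $\theta$ on $w$ is a Laurent polynomial in $q,t$ with integer coefficients, so
\begin{equation}\label{theta}
\theta w=\pm q^3t\,w ,
\end{equation}
with a sign that does not depend on $q$ and $t$. Since $P$ has rank one, we also obtain the following.

\begin{lemma}\label{unique}
The module $\LK_n(q,t)$ has at most one composition factor of degree $2$, counted with multiplicity. Its top layer is $Kw$. All other composition factors have degree at most $1$.
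\end{lemma}

\begin{Prop}\label{two}
Let $V$ be simple of degree $2$, with $\dim V<(n-4)(n-5)$. Then $V$ is a composition factor of a monomial module or of some $\LK_n(q,t)$.
\end{Prop}

\begin{proof}
By Corollary \ref{dim}, $\rho=1$. By \eqref{Q}, $\rho$ is the rank of $\alpha_1\alpha_2$ on the top layer $E$.

Choose a subspace $S_1\otimes S_2$ of $E$ which is simple under $s_1,\eta_1,s_2,\eta_2$. The operator $\theta^2$ commutes with these operators and with $\theta$, so it is a scalar on $E$. Hence
\[
E=(S_1\otimes S_2)+\theta(S_1\otimes S_2),\qquad \theta(S_1\otimes S_2)\cong S_2\otimes S_1 .
\]
If this sum were direct, $\rho$ would be even. So $E=S\otimes S$ for a single simple module $S$, on which $\alpha\neq0$. By Schur's lemma, $\theta$ is a scalar $\tau$ times the exchange of the two factors.

If $S=S(q)$, then by \eqref{theta} $E$ is the top layer of $\LK_n(q,t)$ for a suitable $t$.

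If $S=T(u)$, choose $\mu$ with $\mu^2=u$. The top layer of $\Mon_n^2(\mu,\nu)$ is spanned by the $f_{\{j,k\}}$ with $j\in\{1,2\}$ and $k\in\{4,5\}$, and it is $T(u)\otimes T(u)$. Counting crossings shows that $\theta$ acts as $\mu^4\nu$ times the exchange. We take $\nu=\tau\mu^{-4}$.

In both cases Proposition \ref{compare} applies.
\end{proof}

\section{The Reducible Lawrence--Krammer Representations}

In this section $n\geq10$ and $V=\LK_n(q,t)$. By Lemmas \ref{def} and \ref{unique} and Proposition \ref{one}, $V$ is deficient as soon as its composition factor of degree $2$ is.

\subsection{The Cases $q=1$ and $t=\pm1$}

\begin{Prop}\label{easy}
If $q=1$ or $t=\pm1$, then $V$ is deficient.
\end{Prop}

\begin{proof}
For $q=1$ the module $V$ is $\Mon_n^2(1,t)$.

For $t=\pm1$, consider $M=\Bur_n(q)\otimes\Bur_n(q)$, which is deficient by (F4). On $M$ each $x_a$ acts as $x_a\otimes1+1\otimes x_a+x_a\otimes x_a$. So $M$ has degree at most $2$, and its top layer has basis $f\otimes f'$, $f'\otimes f$, where $f=f_2-f_1$ and $f'=f_5-f_4$.

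On this plane $s_i=-q$ and $\eta_i=0$. The braid $\theta$ exchanges the two coordinate lines. Since $\Delta_6^2$ acts by $q^{12}$, we have $\theta^2=q^6$ as in Section 6. Hence both $q^3$ and $-q^3$ are eigenvalues of $\theta$. By \eqref{theta} and Proposition \ref{compare}, the factor of $V$ of degree $2$ is a composition factor of $M$.
\end{proof}

\subsection{A criterion for a kernel}

From now on $q\neq1$. By \eqref{lk}, the space $x_iV$ is spanned by $v_{i,i+1}$ and the differences $v_{i+1,k}-v_{ik}$ and $v_{j,i+1}-v_{ji}$. Hence
\begin{equation}\label{span}
v_{jk}\in x_jV+\dots+x_{k-1}V,\qquad v_{1k}-v_{12}\in x_2V+\dots+x_{k-1}V .
\end{equation}

The stabilizer of $e_1$ is generated by $\s_1$, $\Delta_3^2$ and $\s_3,\dots,\s_{n-1}$, and each of these preserves the line $Kv_{12}$. So every arc $b=g(e_1)$ determines a line $V_b=Kgv_{12}$. We write $V^{B_n}$ for the space of invariant vectors.

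\begin{lemma}\label{hook}
Let $b$ and $c$ be arcs with the same endpoints. Suppose that $b,d_1,d_2,d_3$ and $c,d_1,d_2,d_3$ are embedded paths of arcs, with disc neighbourhoods $Y$ and $Y'$. If $Y$ is not isotopic to $Y'$ and
\[
V_b\subseteq V^{B_n}+x_cV,
\]
then $V$ is deficient.
\end{lemma}

\begin{proof}
Choose a braid $\varphi$ carrying $e_1,e_2,e_3,e_4$ to $b,d_1,d_2,d_3$. Put $L=\varphi\,\LK_5(q,t)$, a $B(Y)$-submodule of $V$. By \eqref{span} and the hypothesis,
\[
L\subseteq U:=V^{B_n}+x_cV+x_{d_1}V+x_{d_2}V+x_{d_3}V .
\]

The $B(Y)$-module $V/L$ has degree at most $1$, because $x_1x_4V=Kw\subseteq\LK_5(q,t)$. By Proposition \ref{one} and (F1), there is a pure braid $g$, supported in $Y$ and pseudo-Anosov there, which acts trivially on $V/L$.

Let $Z$ be a disc with five punctures that is disjoint from $Y'$. Then $B(Z)$ preserves $U$. Since $V$ has degree at most $2$, the $B(Z)$-module $U$ has degree at most $1$. So there is a pure braid $h$, supported in $Z$ and pseudo-Anosov there, which acts trivially on $U$ and hence on $L$.

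We can choose $Z$ so that $\partial Y$ cannot be isotoped off it. Indeed, such a disc and its image under a high power of a pseudo-Anosov class of $D\setminus Y'$ together fill $D\setminus Y'$. A curve disjoint from both, and surrounding the five punctures of $Y'$ and no others, is isotopic to $\partial Y'$.

With this choice $h$ does not fix $\partial Y$, which is the canonical reduction system of $g$. So $g$ and $h$ do not commute, and by (F2) they generate a free group $\Gamma$ of rank two. The group $\Gamma$ preserves $L$, and acts through cyclic groups on both $L$ and $V/L$. Its commutator subgroup acts trivially on both, and therefore acts on $V$ through an abelian group. The second derived subgroup of $\Gamma$ thus lies in the kernel. It is nontrivial and contains no nontrivial central braid.
\end{proof}

\subsection{The Cases $t=1/q$ and $t=1/q^n$}

\begin{Prop}\label{TL}
If $qt=1$, then $V$ is deficient.
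\end{Prop}

\begin{proof}
Take $c=e_2$, $b=\s_1^2(e_2)$ and $(d_1,d_2,d_3)=(e_3,e_4,e_5)$. Thus $b$ is $c$ hooked around the first puncture. The disc $Y=\s_1^2(Y')$ is not isotopic to $Y'$, because the curve around $e_1$ crosses $\partial Y'$ essentially.

Since $\s_1\s_2v_{12}=v_{23}$, the line $V_b$ is spanned by
\[
\s_1^2v_{23}=(1-q+q^2)\,v_{23}+q(1-q)\bigl(v_{13}-(tq^2+1-q)\,v_{12}\bigr).
\]
When $qt=1$ the last bracket is $v_{13}-v_{12}$. So $V_b\subseteq x_2V$, and Lemma \ref{hook} applies.
\end{proof}

Put $p=q^{-1}$ and $\omega=\sum_{j<k}p^{\,j+k}v_{jk}$. Summing two geometric series in \eqref{lk} gives
\begin{equation}\label{omega}
\s_i\omega=\omega+p^{\,i}(t-p^n)\,v_{i,i+1}.
\end{equation}
Conversely, if $\sum c_{jk}v_{jk}$ is invariant, then \eqref{lk} gives $c_{ik}=qc_{i+1,k}$ for $k>i+1$ and $c_{ji}=qc_{j,i+1}$ for $j<i$. So it is a multiple of $\omega$. Hence $V^{B_n}\neq0$ exactly when $q^nt=1$, in agreement with \cite{Lev,HS}.

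\begin{Prop}\label{inf}
If $q^nt=1$, then $V$ is deficient.
\end{Prop}

\begin{proof}
Take
\[
c=\gamma(e_1),\qquad b=\s_{n-1}^{-1}\cdots\s_2^{-1}(e_1),\qquad (d_1,d_2,d_3)=(e_1,e_2,e_3).
\]
The arcs $b$ and $c$ join $1$ to $n$ on opposite sides of the line of punctures. The loop $b\cup c$ winds around the puncture $5$, which is outside $Y$ and $Y'$. So $Y$ and $Y'$ are not isotopic.

We have $x_cV=\gamma x_1V$. By \eqref{rot}, this space contains
\begin{equation}\label{xc}
v_{1n}\qquad\text{and}\qquad v_{1j}-t\,v_{jn}\quad(1<j<n).
\end{equation}

From \eqref{lk} we get, for $j<i$,
\[
\s_i^{-1}v_{ji}=p\,v_{j,i+1}+(1-p)\,v_{ji}-p(1-p)\,v_{i,i+1}.
\]
Put $\kappa=q^2-q$. Define $\pi_1=-1$, $\pi_j=\kappa p^{\,j}$ for $1<j<n$, and $\pi_n=p^{\,n-2}$. These numbers have sum zero. An induction on $n$ then shows that $V_b$ is spanned by
\[
v=\s_{n-1}^{-1}\cdots\s_2^{-1}v_{12}=-\sum_{j<k}\pi_j\pi_k\,v_{jk}.
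\]
In $v+\kappa^2\omega$ the terms with $1<j<k<n$ cancel, and we find
\[
v+\kappa^2\omega\equiv\kappa\sum_{1<j<n}p^{\,j-1}\bigl(v_{1j}-p^nv_{jn}\bigr)\pmod{Kv_{1n}} .
\]
When $t=p^n$, this vector lies in $x_cV$ by \eqref{xc}, and $\omega$ is invariant by \eqref{omega}. Lemma \ref{hook} applies.
\end{proof}

\subsection{Proof of Theorem B}

\begin{lemma}\label{rest}
Let $n\geq10$. If $V$ is reducible and not deficient, then $q\neq1$, $q^nt^2=1$, and $V$ has a composition factor of dimension $n-1$ and degree $1$.
\end{lemma}

\begin{proof}
By Propositions \ref{easy}, \ref{TL} and \ref{inf}, we have $q\neq1$, $t\neq\pm1$, $qt\neq1$ and $q^nt\neq1$. So $V$ has no trivial submodule. By \eqref{span} it has no trivial quotient. By Lemma \ref{unique}, the first or the last factor of a composition series has degree at most $1$. Hence $V$ has a composition factor $V_1$ of degree exactly $1$.

The top layer $x_1V_1$ is a simple subquotient of $x_1V$ for the operators $s=\s_1$ and $\eta=\s_1+x_1x_2$. The space $x_1V$ has basis $v_{12},u_3,\dots,u_n$. Put $z=v_{12}+u_3$. In addition to \eqref{uk}, a direct computation gives
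\[
sv_{12}=tq^2v_{12},\qquad \eta v_{12}=z,\qquad \eta u_3=q(1-qt)\,z .
\]
So the plane $\Pi$ spanned by $v_{12}$ and $u_3$ is invariant, and $x_1V/\Pi$ is a sum of copies of $S(q)$. We claim that $x_1V_1\cong S(q)$. If not, it is a subquotient of $\Pi$, and Proposition \ref{one} leaves two cases.

If $x_1V_1\cong T(u)$, then it is all of $\Pi$. The relation $\eta^2=\eta$ gives $1+q(1-qt)=1$, so $qt=1$. This was excluded.

If $x_1V_1\cong S(q')$ with $q'\neq q$, then $-q'=tq^2$. The corresponding eigenline of $s$ in $\Pi$ is $Kv_{12}$, which is not invariant under $\eta$. So $S(q')$ is a quotient of $\Pi$ on which $\eta=0$, and it must be $\Pi/Kz$. But
\[
sz=-qz+q^2(t+1)\,v_{12}
\]
lies in $Kz$ only when $t=-1$. This was also excluded.

By Proposition \ref{one}, $V_1$ is therefore a composition factor of the reduced Burau module with parameter $q$. Comparing the actions of $\Delta_n^2$ gives $q^n=q^{2n}t^2$, that is, $q^nt^2=1$.

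Since $t\neq\pm1$, we have $q^n\neq1$. The reduced Burau module then has no trivial composition factor. It has at most one nontrivial factor, because $x_1$ has rank one on it. So it is simple, and $\dim V_1=n-1$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $n\geq11$, and suppose that $V$ is reducible but not deficient. By Lemma \ref{rest}, $q\neq 1$ and $q^nt^2=1$.

Put $L=\LK_{n-1}(q,t)$. The $B_{n-1}$-module $V/L$ has degree at most $1$, so it is deficient. By Lemma \ref{def}(b) and (c), $L$ is not deficient. Since $q^{n-1}t^2\neq1$, Lemma \ref{rest} for $n-1$ strands shows that $L$ is simple.

As $L$ has degree $2$, it occurs in the restriction to $B_{n-1}$ of the composition factor $V_2$ of $V$ of degree $2$. By Lemma \ref{rest},
\[
\dim V_2\leq\binom n2-(n-1)=\dim L .
\]
So $V_2$ restricts to $L$, and $\Delta_{n-1}^2$ acts on $V_2$ by a scalar. The non-central braid $[\Delta_{n-1}^2,\s_{n-1}]$ then acts trivially on $V_2$. Hence $V$ is deficient, a contradiction.
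\end{proof}

\section{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem A]
By Lemma \ref{def}(b), some composition factor $V_0$ of $V$ is not deficient. By Proposition \ref{deg} and Lemma \ref{def}(a), we may twist $V_0$ so that it has degree $k\leq3$.

If $k=3$, Corollary \ref{dim} gives $\dim V_0\geq\binom{n-6}3>(n-4)(n-5)$, which is impossible. Proposition \ref{one} excludes $k\leq1$. So $k=2$.

Monomial modules are deficient, so Proposition \ref{two} shows that $V_0$ is a composition factor of some $\LK_n(q,t)$. This module is then not deficient. By Theorem B it is simple, and therefore equal to $V_0$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $V$ be a faithful representation of dimension at most $n(n-1)/2$. Extend the scalars to an algebraic closure. Since $n(n-1)/2<d(n)$, Theorem A shows that $V$ has a composition factor of dimension $n(n-1)/2$ which is a twist of a simple $\LK_n(q,t)$. This factor must be all of $V$.

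Over $\mathbb R$ and $\mathbb C$ the bound is attained, because $\LK_n(q,t)$ is faithful when $q$ and $t$ are algebraically independent \cite{Big2,Kr2}.
\end{proof}

\appendix
\section{Table of the Kernels}

The table lists the reducible specializations found in \cite{Lev}, in both sets of parameters, with the reason why each has a non-central kernel for $n\geq11$.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|l|}
\hline
Value of $l$ & Relation & Source of the kernel\\
\hline
$-r^3$ & $t=-1$ & tensor square of the Burau module (Proposition \ref{easy})\\
\hline
$r$ & $qt=1$ & arc hooked around a puncture (Proposition \ref{TL})\\
\hline
$r^{3-2n}$ & $q^nt=1$ & arc passed around all the punctures (Proposition \ref{inf})\\
\hline
$\pm r^{3-n}$ & $q^nt^2=1$ & restriction to $B_{n-1}$ (Section 7.4)\\
\hline
\end{tabular}
\end{center}

\end{document}
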